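\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}

\begin{document}

\title{Entire solutions of the Allen-Cahn equation and non minimizing cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which minimal cones occur at infinity of bounded entire solutions of
$\Delta u+u-u^3=0$. For every compact group of symmetries, we prove that the least energy
density of a nonconstant equivariant solution is the least density of an equivariant minimal
cone bounding two phases, and that the isolated multiplicity one cones of least density all
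occur. The cone may be unstable or singular, and no desingularization of it is needed.
The same method shows that the cones over all minimal isoparametric hypersurfaces and over
all Lawson surfaces occur. In the opposite direction, we find stationary cones of
multiplicity one in the plane which do not occur.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

We consider bounded solutions of the Allen-Cahn equation
\begin{equation}\label{ac}
\Delta u+u-u^3=0
\end{equation}
in $\R^{n+1}$. By the maximum principle, they satisfy $|u|\le1$. We set
\[
W(u):=\tfrac14(1-u^2)^2,\qquad e(u):=\tfrac12|\nabla u|^2+W(u),\qquad
u_1(t):=\tanh(t/\sqrt2),
\]
and $\sigma:=\int_\R(u_1')^2$. By Modica's monotonicity formula \cite{Mod}, the quantity
\[
M(u,r):=\frac n{\sigma r^n}\int_{B_r}e(u)
\]
is nondecreasing in $r$ when $u$ is entire. We denote its limit by $\cA(u)$. When this limit
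is finite and positive, $u$ looks at large scales like a minimal cone whose link has area
$\cA(u)$. This leads to the following question.

\medskip
{\bf The realization problem:} {\em Which minimal cones occur at infinity of an entire
solution of \eqref{ac}?}
\medskip

Pacard and Wei \cite{PW} gave a positive answer for area minimizing cones with an isolated
singularity, and obtained from the Simons cone the first nonplanar stable solutions in $\R^8$.
Their solutions were then used as barriers to construct global minimizers \cite{LWW}, see also
\cite{LS}. It is now known that, in dimension at most $7$, stable solutions are one dimensional
\cite{OAI} and complete two-sided stable minimal hypersurfaces are flat \cite{HLW}. In these
dimensions, nonflat examples can therefore only come from unstable objects.

Much less is known about cones which do not minimize area. The method of \cite{PW} starts from
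a smooth, nondegenerate minimal hypersurface asymptotic to the cone. For minimizing cones, it
is provided by the Hardt-Simon foliation. For other cones, it has to be found case by case
(see \cite{FK} for isoparametric cones, and \cite{AKR} for related gluing results). Cabr\'e
and Terra \cite{CT} treated the Simons cones in all even dimensions, using a reflection which
exchanges the two sides and whose fixed points, in doubly radial variables, form the cone.

In this paper we give a method which works directly with the cone. To state the results,
we need the following definition.

\begin{definition}\label{def:cycle}
Assume that $n\ge2$. A {\em minimal cycle} is a pair $(V,s)$, where $V\ne0$ is a stationary
integral $(n-1)$-varifold in $S^n$ and the {\em phase} $s$ is a locally constant function from
$S^n\setminus{\rm spt}\,V$ to $\{\pm1\}$. We require the multiplicity of $V$ to be odd almost
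everywhere on the reduced boundary of $\{s=1\}$, and even almost everywhere else. The {\em
area} $|V|$ is the mass of $V$. The cycle has {\em multiplicity one} if $|V|$ is the perimeter
of $\{s=1\}$.
\end{definition}

A closed embedded minimal hypersurface of $S^n$, with $s=\pm1$ on its two sides, is the basic
example. If $0<\cA(u)<\infty$, every sequence $u(R_j\,\cdot)$ with $R_j\to\infty$ subconverges
to the cone over a minimal cycle of area $\cA(u)$, in the sense of Lemma~\ref{le:blow}. We
call these limits the {\em blow-downs} of $u$. We say that $u$ is {\em asymptotic} to a cone
if, as varifolds, all its blow-downs equal this cone with multiplicity one. The sets
$R^{-1}\{u=0\}$ then converge to the cone, locally in the Hausdorff sense.

Let $G$ be a closed subgroup of $O(n+1)$ and let $\chi:G\to\{\pm1\}$ be a continuous
homomorphism, possibly trivial. A function is {\em equivariant} if $f\circ g=\chi(g)f$ for all
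$g\in G$. A minimal cycle is equivariant if $V$ is $G$-invariant and $s$ is equivariant. Let
$\mathfrak m$ be the infimum of the areas of equivariant minimal cycles. Our first result is
the following.

\begin{theorem}\label{main1}
Assume that $n\ge2$ and that $S^n$ carries a nonconstant continuous equivariant function.
Let $a\in(-1,1)$ if $\chi$ is trivial, and $a=0$ otherwise.
\begin{itemize}
\item[(i)] We have $0<\mathfrak m<\infty$, and $\cA(u)\ge\mathfrak m$ for every nonconstant
equivariant entire solution of \eqref{ac}. Equality holds for some such solution with $u(0)=a$.
\item[(ii)] Let $(V,s)$ be an equivariant minimal cycle of multiplicity one and area
$\mathfrak m$. Assume that it is isolated, in the sense that, for some $\kappa>0$, no
equivariant minimal cycle $(V',s')$ of area $\mathfrak m$ satisfies
$0<\|s'-s\|_{L^1}\le\kappa$. Then there is an equivariant entire solution with $u(0)=a$ which
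is asymptotic to the cone over $V$.
\end{itemize}
\end{theorem}

The method also applies to constraints which do not come from a group. This allows us to treat
two classical families in full.

\begin{theorem}\label{main2}
Assume that $\Lambda\subset S^n$, $n\ge2$, is a closed minimal isoparametric hypersurface,
homogeneous or not. Then, for every $a\in(-1,1)$, there is an entire solution of \eqref{ac}
with $u(0)=a$ which is asymptotic to the cone over $\Lambda$.
\end{theorem}

\begin{theorem}\label{main3}
For all $m,k\ge1$, there is an entire solution of \eqref{ac} in $\R^4$ which is asymptotic to
the cone over the Lawson surface $\xi_{m,k}$, of genus $mk$.
\end{theorem}

All the cones of Theorem~\ref{main3} are unstable. So are those of Theorem~\ref{main2} when
$(n-2)^2<4(g-1)(n-1)$, where $g$ is the number of distinct principal curvatures.

One could hope that every stationary cone which bounds two phases occurs. When $n=1$, such a
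cone of multiplicity one is an even number of rays whose unit directions add up to zero. Unions
of lines occur when the lines are nearly parallel \cite{DKPW}, and for generic directions
\cite{KLPW}. We show that there is a further obstruction.

\begin{theorem}\label{main4}
Given $k\ge2$ and $\kappa>0$, there is $\delta_0>0$ with the following property. Assume that a
solution of \eqref{ac} in $\R^2$ is asymptotic to the union of the rays
\[
\{y=a_jx,\ x\ge0\}\quad\text{and}\quad\{y=b_jx,\ x\le0\},\qquad j=1,\dots,k,
\]
where $a_1<\dots<a_k$, $b_1<\dots<b_k$ and $\delta:=\max_j\max(|a_j|,|b_j|)\le\delta_0$. Then
$|a_j-b_j|\le\kappa\delta$ for all $j$.

In particular, for small $\epsilon>0$, no solution is asymptotic to the stationary cone formed
by the six rays with directions $(\pm\sqrt{1-\epsilon^2c^2},\,\epsilon c)$, $c\in\{-3,1,2\}$.
\end{theorem}

For the sine-Gordon potential, an exact result of this kind follows from the classification of
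Liu and Wei \cite{LW}, which rests on integrability. Equation \eqref{ac} is not known to have
such a structure. We use instead the integrability of the Toda system, which is known to govern
nearly parallel interfaces \cite{DKPW}, \cite{WW}.

\begin{remark}
These results do not solve the realization problem completely. We do not know whether every
minimal cone with an isolated singularity occurs when $n\ge3$. Nor do we classify the stable
solutions in $\R^8$, which would require a classification of the stable cones in this dimension.
\end{remark}

\section{Plan of the paper}

In section 3, we recall how minimal cycles arise from solutions, and we bound the area of the
hypersurfaces parallel to a minimal cycle. Section 4 contains the main estimate: {\em every}
solution of a Dirichlet problem in a large ball has, at every scale, asymptotically no more
energy than the cone over its boundary data. This frees us from any minimizing property, and in
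section 5 we produce solutions by a fixed point argument. Theorem~\ref{main1} is proven in
section 6, and Theorems~\ref{main2} and \ref{main3} in section 7. Section 8 contains the proof
of Theorem~\ref{main4} and does not use sections 5 to 7.

\section{The geometry of minimal cycles}

We will use the following result of Hutchinson and Tonegawa \cite[Theorem 1]{HT}. Let
$r_j\to\infty$, and let $u_j$ be solutions of \eqref{ac} in $B_{r_j}$ with $|u_j|\le1$ and
$M(u_j,r_j)$ bounded. Along a subsequence, the following holds in $B_1$.
\begin{itemize}
\item The normalized energy measures of $u_j(r_j\,\cdot)$, together with the tangent planes to
the level sets, converge to a stationary integral varifold.
\item The difference between the gradient and potential parts of the energy tends to $0$ in
$L^1_{\rm loc}$.
\item Away from the support of the varifold, the functions converge locally uniformly to $\pm1$.
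\item The multiplicity is odd on the reduced boundary of the limit phase, and even elsewhere.
\end{itemize}
A stationary varifold whose density ratios at the origin are constant is a cone
\cite[\S19]{Sim}. We obtain the following lemma.

\begin{lemma}\label{le:blow}
Assume in addition that $n\ge2$ and that $M(u_j,\theta r_j)\to A>0$ for all $\theta\in(0,1]$.
Then the limit is the cone over a minimal cycle $(V,s)$ of area $A$, and
$u_j(r_jx)\to s(x/|x|)$ in $L^1(B_1)$. If the $u_j$ are equivariant, so is the cycle.
\end{lemma}

Given a minimal cycle, we set $K:={\rm spt}\,V$ and define the signed distance
$d:=s\,{\rm dist}(\cdot,K)$ on $S^n$. It is Lipschitz, and $|\nabla d|=1$ almost everywhere.
Sweeping out by parallel hypersurfaces is a classical device in positive Ricci curvature, see
\cite{Zhou} and, for phase transitions, \cite{Gua}. We need a version which assumes no
regularity.

\begin{lemma}\label{le:par}
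For almost every $t\in(-\pi,\pi)$, we have
\[
\alpha(t):=\cH^{n-1}(\{d=t\})\le|V|\,\cos^{4(n-1)}(t/2).
\]
\end{lemma}

\begin{proof}
The function $\rho:=|d|<\pi$ is locally semiconcave on $S^n\setminus K$. Let $x\notin K$ be a
point where it has a second order expansion. Let $r:=\rho(x)$, let $y\in K$ be nearest to $x$,
and let $\gamma$ be the great circle through $x$ and $y$. Denote by $\mathcal R$ the rotation of
angle $r$ in the plane of $\gamma$ which sends $y$ to $x$. For $z\in K$ near $y$,
\[
\rho(\mathcal Rz)\le{\rm dist}(\mathcal Rz,z)=r-\tan(r/2)\,{\rm dist}(z,\gamma)^2+o(|z-y|^2).
\]
Hence the function $\rho(\mathcal Rz)+\tan(r/2)\,{\rm dist}(z,\gamma)^2$ has, up to
$o(|z-y|^2)$, a maximum on $K$ at $y$. Its gradient at $y$ is a unit vector tangent to $\gamma$.
A stationary varifold of codimension one cannot touch a strictly mean convex boundary from the
inside \cite{Whi}. So the trace of the Hessian of this function on $\gamma^\perp$ is
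nonpositive. Since $\rho$ is linear on the segment from $y$ to $x$, we get
\[
\Delta\rho\le-2(n-1)\tan(\rho/2)
\]
at $x$. By semiconcavity, this holds on $S^n\setminus K$ in the sense of distributions.

We test this inequality with functions of $d$ and use the coarea formula. We find that
$\alpha(t)\cos^{-4(n-1)}(t/2)$ is, up to a null set, nonincreasing on $(0,\pi)$ and
nondecreasing on $(-\pi,0)$. Let $\alpha_\pm$ be its one-sided limits at $0$.

The set $K$ is compact and rectifiable, and the monotonicity formula gives $V$ a uniform lower
density bound on $K$. Therefore the Minkowski content of $K$ is $\cH^{n-1}(K)$\cite[Theorem 2.104]{AFP}, which means that $\alpha_++\alpha_-=2\cH^{n-1}(K)$. By lower
semicontinuity, the perimeter $p$ of $\{s=1\}$ is at most $\alpha_+$ and at most $\alpha_-$.
The multiplicity is at least $2$ off the reduced boundary, so
\[
\alpha_\pm\le2\cH^{n-1}(K)-p\le|V|.\qedhere
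\]
\end{proof}

\section{An energy estimate for the Dirichlet problem}

We write $P:=\frac12|\nabla u|^2-W(u)$ and $S:=(1-u^2)/\sqrt2$, so that $2W=S^2$. The next lemma
is a local form of Modica's gradient bound \cite{Mod0}. The differential inequality for
$S-|\nabla u|$ on which it rests is also used in \cite{LLW}.

\begin{lemma}\label{le:mod}
Assume that $u\in C^2(\overline B_R)$ solves \eqref{ac}, that $|u|\le1$ and that $R\ge4$. Then
\[
\int_{B_R}P_+\le\int_{\partial B_R}\big(|\nabla u|+|\nabla u|^2\big),
\qquad\text{and}\qquad P\le Ce^{-cR}\ \text{ in }B_{R/2},
\]
where $c,C>0$ only depend on $n$. In particular, $P\le0$ for entire solutions.
\end{lemma}

\begin{proof}
Let $w:=(|\nabla u|-S)_+$. Where $w>0$, we have $\Delta|\nabla u|\ge(3u^2-1)|\nabla u|$ and
$\Delta S=2u^2S-\sqrt2\,|\nabla u|^2$. Hence
\[
\Delta w\ge(2u^2+\sqrt2\,|\nabla u|)\,w\ge(1+u^2)\,w .
\]
Thus $\Delta w\ge w$ and $\Delta w^2\ge w^2$ weakly in $B_R$. The function
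$\psi:=1-e^{|x|-R}$ is nonnegative and satisfies $-\Delta\psi+\psi\ge1$. On $\partial B_R$, we
have $\psi=0$ and $\partial_r\psi=-1$. Testing with $\psi$ gives
$\int_{B_R}w^i\le\int_{\partial B_R}w^i$ for $i=1,2$. Since $P_+\le w+w^2$ and
$w\le|\nabla u|$, the first estimate follows.

By interior estimates, $w\le C$ in $B_{R-1}$. Comparison with multiples of
$\sum_i\cosh(x_i-x_i^0)$, for $x^0\in B_{R/2}$, gives the second estimate.
\end{proof}

For $\phi\in H^1(S^n)$, we define
\[
F_R(\phi):=\frac R\sigma\int_{S^n}\Big(\frac{|\nabla\phi|^2}{2R^2}+W(\phi)\Big).
\]
The use of the Pohozaev identity to compare a solution with the homogeneous extension of its
boundary data goes back to Knops and Stuart \cite{KS}. Lemma~\ref{le:mod} allows us to apply it
here.

\begin{proposition}\label{pr:en}
Assume that $u\in C^2(\overline B_R)$ solves \eqref{ac}, that $|u|\le1$, and that
$\phi:=u(R\,\cdot)|_{S^n}$ satisfies $F_R(\phi)\le A_0$. There are $R_0$ and $C$, only depending
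on $n$ and $A_0$, such that, if $R\ge R_0$,
\begin{equation}\label{top}
M(u,R)\le F_R(\phi)+CR^{-1/2},
\end{equation}
and, for $0<r\le r'\le R$,
\begin{equation}\label{mon}
M(u,r)+\frac n\sigma\int_{B_{r'}\setminus B_r}|x|^{-n}(\partial_ru)^2\le M(u,r')+CR^{-1/2}.
\end{equation}
Moreover, if $\phi\equiv\pm1$, then $u\equiv\pm1$.
\end{proposition}

\begin{proof}
We have ${\rm div}\,\big(e(u)\,x-(x\cdot\nabla u)\nabla u\big)=n\,e(u)-P$. Integration over $B_r$
gives
\begin{equation}\label{poh}
\int_{B_r}\big(n\,e(u)-P\big)=r\int_{\partial B_r}\big(e(u)-(\partial_ru)^2\big).
\end{equation}
For $r=R$, this reads
\begin{equation}\label{pohR}
n\int_{B_R}e(u)+\frac R2\int_{\partial B_R}(\partial_ru)^2=\sigma R^nF_R(\phi)+\int_{B_R}P .
\end{equation}
Since $n\,e(u)-P=\frac{n-1}2|\nabla u|^2+(n+1)W$, the last assertion follows.

Let $D:=\int_{\partial B_R}|\nabla u|^2$. Its tangential part is at most $2\sigma A_0R^{n-1}$.
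By Lemma~\ref{le:mod} and the Cauchy-Schwarz inequality,
$\int_{B_R}P_+\le CR^{n/2}D^{1/2}+D$. Hence \eqref{pohR} gives
\[
RD\le C\,(R^n+R^{n/2}D^{1/2}+D).
\]
For large $R$, we deduce that $D\le CR^{n-1}$, and then that $\int_{B_R}P_+\le CR^{n-1/2}$.
Inserting this in \eqref{pohR} proves \eqref{top}.

Next, \eqref{poh} can be written as
\[
\frac\sigma n\,\partial_rM(u,r)=r^{-n}\int_{\partial B_r}(\partial_ru)^2-r^{-n-1}\int_{B_r}P .
\]
The integral of $r^{-n-1}\int_{B_r}P_+$ over $(R/2,R)$ is at most $CR^{-1/2}$. Its integral over
$(0,R/2)$ is at most $CRe^{-cR}$, by Lemma~\ref{le:mod}. This proves \eqref{mon}.
\end{proof}

\section{The fixed point argument}

Let $H_t$ denote the heat semigroup of $S^n$.

\begin{definition}
A {\em class} is a closed convex cone $\cS\subset C(S^n)$ such that:
\begin{itemize}
\item[(i)] $H_t\cS\subset\cS$ for all $t>0$;
\item[(ii)] $\varphi\circ f\in\cS$ whenever $f\in\cS$ and $\varphi:\R\to\R$ is continuous, odd
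and nondecreasing;
\item[(iii)] $\cS$ contains either all the constants, or no constant other than $0$.
\end{itemize}
A function $v$ on a ball, or on $\R^{n+1}$, is {\em of class} $\cS$ if its slices
$v(r\,\cdot)|_{S^n}$ all belong to $\cS$. A number $a$ is {\em admissible} if $a\in(-1,1)$ in the
first case of (iii), and if $a=0$ in the second.
\end{definition}

The continuous equivariant functions form a class.

\begin{proposition}\label{pr:ex}
Let $\cS$ be a class and let $a$ be admissible. Assume that $d\in\cS$ is Lipschitz, that
$|\nabla d|=1$ almost everywhere, and that $\cH^{n-1}(\{d=t\})\le A$ for almost every $t$. Then
there is a nonconstant entire solution $u$ of \eqref{ac}, of class $\cS$, such that
\[
u(0)=a\qquad\text{and}\qquad\cA(u)\le A .
\]
\end{proposition}

\begin{proof}
{\em Step 1. The boundary data.} Fix $R$ large. For $\tau\in[-\infty,\infty]$, let
$\phi_\tau:=u_1(R(d-\tau))$, so that $\phi_{\mp\infty}\equiv\pm1$. If $\cS$ contains the
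constants, all these functions belong to $\cS$. Otherwise, we only use $\phi_0\in\cS$. By the
coarea formula, for finite $\tau$,
\begin{equation}\label{bd}
F_R(\phi_\tau)=\frac R\sigma\int u_1'\big(R(t-\tau)\big)^2\,\cH^{n-1}(\{d=t\})\,dt\le A .
\end{equation}
The family $(\phi_\tau)$ is compact in $H^1\cap C^0$. We can therefore choose $\epsilon>0$ such
that, for all $\tau$, the smooth function $\tilde\phi_\tau:=H_\epsilon\phi_\tau$ satisfies
\[
\|\tilde\phi_\tau-\phi_\tau\|_{L^\infty}+|F_R(\tilde\phi_\tau)-F_R(\phi_\tau)|\le1/R .
\]

{\em Step 2. An invariant convex set.} Let $\mathcal K$ be the set of $v\in C(\overline B_R)$ of
class $\cS$ such that $|v|\le1$. It is closed and convex. For $v\in\mathcal K$, let $T_\tau v$ be
the solution of
\[
(-\Delta+2)\,T_\tau v=f:=3v-v^3\ \text{ in }B_R,\qquad(T_\tau v)(R\,\cdot)=\tilde\phi_\tau .
\]
On $[-1,1]$, the function $3v-v^3$ is odd and nondecreasing, with values in $[-2,2]$. So $f$ is of
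class $\cS$, and $|T_\tau v|\le1$ by the maximum principle.

We claim that $T_\tau v$ is of class $\cS$. Let $\varrho_t$ be the radial part of the diffusion
generated by $\Delta$, started at radius $r>0$. Let $\vartheta$ be its exit time from $B_R$, and
let $\ell_t:=\int_0^t\varrho^{-2}$. The skew product decomposition of Brownian motion gives
\[
(T_\tau v)(r\,\cdot)=\mathbb E\Big[\int_0^\vartheta e^{-2t}H_{\ell_t}\big(f(\varrho_t\,\cdot)\big)\,dt
+e^{-2\vartheta}H_{\ell_\vartheta}\tilde\phi_\tau\Big].
\]
The right hand side is a positive superposition of elements of $\cS$, which proves the claim.
The map $(v,\tau)\mapsto T_\tau v$ is continuous and compact, and its fixed points are solutions of
\eqref{ac} which are smooth in $\overline B_R$.

{\em Step 3. The value at the origin.} Assume first that $\cS$ contains no nonzero constant. By
Schauder's theorem, $T_0$ has a fixed point $u_R$. The constant $u_R(0)$ is the limit of the
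slices of $u_R$, so it belongs to $\cS$ and vanishes.

Assume now that $\cS$ contains the constants. For $\lambda\in[-1,1]$, set
$\tau(\lambda):=-\tan(\pi\lambda/2)$. We apply Schauder's theorem on $\mathcal K\times[-1,1]$ to
\[
(v,\lambda)\longmapsto\big(T_{\tau(\lambda)}v,\ \Pi(\lambda+a-v(0))\big),
\]
where $\Pi$ is the nearest point projection onto $[-1,1]$. Let $(u_R,\lambda)$ be a fixed point.
If $u_R(0)<a$, then $\lambda=1$ and the boundary data are equal to $1$. By
Proposition~\ref{pr:en}, $u_R\equiv1$, which is absurd. The case $u_R(0)>a$ is excluded in the
same way. Hence $u_R(0)=a$.

{\em Step 4. Passing to the limit.} By \eqref{top}, \eqref{mon} and \eqref{bd}, we have
$M(u_R,r)\le A+CR^{-1/2}$ for all $r\le R$. Along a sequence $R_j\to\infty$, the $u_{R_j}$
converge in $C^2_{\rm loc}$ to an entire solution $u$ of class $\cS$, with $u(0)=a$ and
$M(u,r)\le A$ for all $r$. It is not $\pm1$ because $|a|<1$. It is not $0$ because $M(0,r)$ is
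unbounded.
\end{proof}

\section{The proof of Theorem~\ref{main1}}

Let $\cS$ be the class of equivariant functions.

\subsection{The least density}
By approximation and averaging, there is an equivariant polynomial $p$ which is not constant on
$S^n$. It changes sign if $\chi$ is nontrivial. If $\chi$ is trivial, we subtract a constant so
that it does. Let $d$ be the distance in $S^n$ to $\{p=0\}$, multiplied by the sign of $p$. The
level sets of $d$ belong to a semialgebraic family and have empty interior, so their areas are
uniformly bounded. Proposition~\ref{pr:ex} gives a nonconstant equivariant solution with
$\cA(u)<\infty$.

Any nonconstant solution has $\cA(u)>0$. If it is equivariant and $\cA(u)<\infty$, its blow-downs
are cones over equivariant minimal cycles of area $\cA(u)$. Hence $\mathfrak m<\infty$, and
$\cA(u)\ge\mathfrak m$ for every nonconstant equivariant solution.

Take equivariant minimal cycles with $|V_i|\to\mathfrak m$. Their signed distances belong to
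$\cS$. By Lemma~\ref{le:par} and Proposition~\ref{pr:ex}, there are equivariant solutions $u^i$
with $u^i(0)=a$ and $M(u^i,r)\le|V_i|$ for all $r$. As in Step 4, a subsequence converges to a
nonconstant equivariant solution with $u(0)=a$ and $0<\cA(u)\le\mathfrak m$. This proves (i).

\subsection{Identification of the cone}
Let $(V,s)$ be as in (ii). We run the proof of Proposition~\ref{pr:ex} with its signed distance.
We obtain solutions $u_j$ in $B_{R_j}$, with boundary parameters $\tau_j$, which converge to an
entire solution $u$. By (i), $\cA(u)=\mathfrak m$.

For fixed $r$, we have $M(u_j,r)\to M(u,r)$, and this limit tends to $\mathfrak m$ as
$r\to\infty$. Together with \eqref{top} and \eqref{mon}, this has two consequences. First,
$F_{R_j}(\phi_{\tau_j})\to\mathfrak m$. By \eqref{bd} and Lemma~\ref{le:par}, this forces
$\tau_j\to0$. Second, along any subsequence and for any $r_j\to\infty$ with $r_j\le R_j$,
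\begin{equation}\label{pinch}
M(u_j,\theta r_j)\to\mathfrak m\quad\text{for all }\theta\in(0,1],\qquad
\int_{B_{r_j}\setminus B_{r_j/2}}|x|^{-n}(\partial_ru_j)^2\to0 .
\end{equation}

Let $\Phi(u):=(3u-u^3)/2$, so that $\Phi(\pm1)=\pm1$ and $\Phi'=3\sqrt W$. Define
$g_j(r):=\Phi(u_j(r\,\cdot))\in L^1(S^n)$. Since $\tau_j\to0$, we have $g_j(R_j)\to s$. By the
Cauchy-Schwarz inequality and \eqref{pinch},
\[
\sup_{r_j/2\le r\le r_j}\|g_j(r)-g_j(r_j)\|_{L^1}
\le3\int_{B_{r_j}\setminus B_{r_j/2}}|x|^{-n}\sqrt{W(u_j)}\,|\partial_ru_j|\longrightarrow0 .
\]
Therefore, by Lemma~\ref{le:blow}, $g_j(r_j)$ subconverges in $L^1(S^n)$ to the phase of an
equivariant minimal cycle of area $\mathfrak m$.

We claim that there is $r_*$ such that, for all large $j$,
\[
\|g_j(r)-s\|_{L^1}<\kappa\qquad\text{for }r_*\le r\le R_j .
\]
If not, by continuity in $r$, there are a subsequence and radii $r_j\to\infty$, $r_j\le R_j$, such
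that $\|g_j(r_j)-s\|_{L^1}=\kappa$. In the limit, we get an equivariant minimal cycle of area
$\mathfrak m$ whose phase is at distance exactly $\kappa$ from $s$. This has been excluded.

Letting $j\to\infty$ in the claim, we see that every blow-down $(V',s')$ of $u$ satisfies
$\|s'-s\|_{L^1}\le\kappa$. Hence $s'=s$. The area of $V'$ is $\mathfrak m$, which is the perimeter
of $\{s=1\}$, so $V'=V$. This completes the proof. \qed

\section{The proofs of Theorem~\ref{main2} and Theorem~\ref{main3}}

\subsection{Isoparametric hypersurfaces}
We recall the following facts from \cite{Mun}. The hypersurfaces parallel to $\Lambda$ and the two
focal submanifolds, which have codimension at least $2$, are the level sets of a polynomial $F$ on
$S^n$. We call these sets the leaves. The function $\Delta F$ is affine in $F$, and $|\nabla F|^2$
is a multiple of $1-F^2$. The only regular leaf which is minimal is $\Lambda$.

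Let $\cS$ be the set of continuous functions of $F$. The Laplacian preserves the polynomials in
$F$ of degree at most $\ell$, for every $\ell$, so $\cS$ is a class. It contains the constants and
the signed distance to $\Lambda$. By Lemma~\ref{le:par} and Proposition~\ref{pr:ex}, there is a
nonconstant solution $u$ of class $\cS$ with $u(0)=a$ and $\cA(u)\le|\Lambda|$.

Let $(V,s)$ be a blow-down of $u$. The energy density of $u$ only depends on $|x|$ and
$F(x/|x|)$. So the weight of $V$ is a superposition of the volume measures of the leaves, and its
support $K$ is a union of leaves. Since $\cH^{n-1}(K)<\infty$, each regular leaf contained in $K$
is isolated among the leaves of $K$. By the constancy theorem \cite[\S41]{Sim}, such a leaf has
constant multiplicity and is minimal. The focal leaves carry no mass. Hence $V$ is a positive
integer multiple of $\Lambda$, and $|V|\le|\Lambda|$ gives $V=\Lambda$. This proves
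Theorem~\ref{main2}. \qed

\subsection{Lawson surfaces}
For $(z,w)\in S^3\subset\mathbb C^2$, set $p_1:={\rm Re}\,z^{m+1}$ and $p_2:={\rm Re}\,w^{k+1}$.
The set $\{p_1p_2=0\}$ cuts $S^3$ into congruent closed tetrahedra. We call them {\em positive} if
$p_1,p_2\ge0$, {\em negative} if $p_1,p_2\le0$, and {\em mixed} otherwise. After rotations in $z$
and $w$, a mixed tetrahedron is
\[
T=\{x\in S^3:\ |x_2|\le x_1\tan\beta_1,\ |x_4|\le x_3\tan\beta_2\},\qquad
\beta_1=\tfrac\pi{2m+2},\quad\beta_2=\tfrac\pi{2k+2}.
\]
Its boundary is the union of two pairs of faces, $F_0=\{|x_4|=x_3\tan\beta_2\}$ and
$F_1=\{|x_2|=x_1\tan\beta_1\}$. They meet along a geodesic quadrilateral $Q$. One pair is adjacent
to positive tetrahedra, and the other one to negative tetrahedra. Lawson \cite{Law} constructs an
embedded minimal disc $D$ with boundary $Q$, whose interior lies in the interior of $T$. The
surface $\xi:=\xi_{m,k}$ consists of one copy of $D$ in each mixed tetrahedron. Let $s$ be its
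phase, equal to $1$ on the positive tetrahedra and to $-1$ on the negative ones.

The sliding argument in the next proof is that of Kapouleas and Wiygul \cite{KW}.

\begin{lemma}\label{le:law}
The disc $D$ is unique. Moreover, let $s':S^3\to\{\pm1\}$ agree with $s$ on the positive and
negative tetrahedra. Then the perimeter of $\{s'=1\}$ is at least $|\xi|$, with equality only if
$s'=s$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\rho_t$ be the rotation of angle $t$ in the $(x_1,x_3)$-plane. An orbit which meets $T$ does
so in an arc which goes from $F_0$ to $F_1$. This arc reduces to a point exactly on $Q$.

Let $D'$ be another such disc. Suppose that $\rho_tD$ meets $D'$ for some $0<|t|\le\pi$, and take
$|t|$ maximal. Then $|t|\le\pi/2$, and the intersection avoids both boundaries. An interior
intersection of two minimal surfaces persists under small motions, unless the surfaces coincide
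nearby. In the latter case, unique continuation carries the intersection up to a boundary. Both
cases are impossible. Since $D$ and $D'$ separate $F_0\setminus Q$ from $F_1\setminus Q$, they
meet every arc. We conclude that $D=D'$, and that $D$ meets every arc exactly once. The normal
component of the generator of $\rho_t$ is then a nonzero Jacobi field which does not change sign.
So it does not vanish in the interior of $D$.

Consequently, the open set $Z:=\bigcup_{|t|<\pi}\rho_t(D\setminus Q)$ contains $T\setminus Q$ and
is smoothly foliated by minimal surfaces. The vector field $X:=\nabla t/|\nabla t|$ is divergence
free in $Z$.

Assume for instance that $F_0$ is adjacent to positive tetrahedra, and that $\{s'=1\}$ has finite
perimeter. Let $f$ be the characteristic function of $\{s'=1\}$ in $T$, extended to $Z$ by $1$
below $T$ and by $0$ above $T$. The difference $f-1_{\{t<0\}}$ is supported in $T$. We integrate by
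parts, using cutoff functions which vanish near the curve $Q$, and obtain
\[
|Df|(Z)\ge-\int_ZX\cdot Df=|D| .
\]
If equality holds, $f$ only depends on $t$. The arcs shrink to points near $Q$, so
$f=1_{\{t<0\}}$. Finally, $|Df|(Z)$ is the perimeter of $\{s'=1\}$ carried by $T$, and two mixed
tetrahedra only meet along edges. Summing over them completes the proof.
\end{proof}

Let $\mathcal D$ be the product of the dihedral groups, acting on $z$ and on $w$, which preserve
$p_1$ and $p_2$. Let $\iota_1(z,w):=(e^{i\pi/(m+1)}z,w)$ and
$\iota_2(z,w):=(z,e^{i\pi/(k+1)}w)$. We define $\cS$ to be the set of $\mathcal D$-invariant
functions $f\in C(S^3)$ such that
\begin{equation}\label{order}
f\circ\iota_1\iota_2=-f,\qquad p_i\,(f-f\circ\iota_i)\ge0\quad\text{for }i=1,2 .
\end{equation}
The function $f-f\circ\iota_i$ is odd across each hyperplane of $\{p_i=0\}$. So the heat flow
preserves its sign in each wedge, by the maximum principle. It follows that $\cS$ is a class, and
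it contains no nonzero constant. On a positive tetrahedron, \eqref{order} gives
$f\ge f\circ\iota_1\ge f\circ\iota_1\iota_2=-f$. Thus every $f\in\cS$ is nonnegative on the
positive tetrahedra, and nonpositive on the negative ones.

Let us check that the signed distance $d$ to $\xi$ belongs to $\cS$. By the uniqueness of $D$, the
surface $\xi$ is invariant under $\mathcal D$ and $\iota_1\iota_2$, and $d$ has the required
symmetries. The phase $s$ satisfies the inequalities in \eqref{order}, because at each point one
of the two values to be compared is taken in a positive or negative tetrahedron.

Let $\mathcal C:=\{0\le\arg z\le\pi/(m+1)\}$, and let $\mathsf r$ be the reflection across its
bisecting hyperplane. On $\mathcal D$-invariant functions, $\mathsf r$ acts like $\iota_1$. Let
$Z_\pm$ be the closure of $\{s=\pm1\}$, and let $x\in\mathcal C$ with $p_1(x)\ge0$. The distance
from $x$ to $Z_-$ is attained at some $y\in\mathcal C$. If $p_1(y)\le0$, then $\mathsf rx$ is at
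least as close to $y$ as $x$ is. If $p_1(y)>0$, then $\mathsf ry\in Z_-$. In both cases,
\[
{\rm dist}(\mathsf rx,Z_-)\le{\rm dist}(x,Z_-).
\]
In the same way, ${\rm dist}(x,Z_+)\le{\rm dist}(\mathsf rx,Z_+)$. Since
$d={\rm dist}(\cdot,Z_-)-{\rm dist}(\cdot,Z_+)$, we get $d(x)\ge d(\mathsf rx)$. The argument for
$\iota_2$ is identical, so $d\in\cS$.

Lemma~\ref{le:par} and Proposition~\ref{pr:ex} now give a nonconstant solution of class $\cS$ with
$\cA(u)\le|\xi|$. The phase $s'$ of any blow-down $(V',s')$ agrees with $s$ on the positive and
negative tetrahedra. The perimeter of $\{s'=1\}$ is at most $|V'|\le|\xi|$. By
Lemma~\ref{le:law}, $s'=s$ and $V'=\xi$. This proves Theorem~\ref{main3}. \qed

\section{The proof of Theorem~\ref{main4}}

We consider a sequence of solutions as in the statement, for which $\delta\to0$, and we omit the
index. It is enough to prove that
\begin{equation}\label{goal}
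\sum_ja_j^m-\sum_jb_j^m=o(\delta^m)\qquad\text{for }m=1,\dots,k,
\end{equation}
since these power sums determine an ordered $k$-tuple. The constants below only depend on $k$,
and all error terms are uniform in $(x,y)$.

\subsection{The zero set}
As in Gui's Hamiltonian identities \cite{Gui}, we use the divergence free tensor
$\mathbf T:=e(u)\,I-\nabla u\otimes\nabla u$. By Lemma~\ref{le:mod},
\[
\mathbf T_{yy}=u_x^2-P\ge0\qquad\text{and}\qquad\mathbf T_{xx}=u_y^2-P\ge0 .
\]
Let $\zeta_R$ be a radial cutoff function at scale $R$. Integration over a half plane gives
\[
\int\zeta_R\,\mathbf T_{yy}(x,y_0)\,dx=-\int_{y>y_0}(\mathbf Te_y)\cdot\nabla\zeta_R ,
\]
and there is a similar identity on vertical lines. By the result of \cite{HT} recalled in section
3, the blow-down of $\mathbf T$ is $\sigma\,\tau\otimes\tau$ times arc length on the rays, where
$\tau$ is the unit tangent. Letting $R\to\infty$, we get, for all $x_0$ and $y_0$,
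\begin{equation}\label{ham}
\int\mathbf T_{yy}(x,y_0)\,dx\le C\delta,\qquad\int\mathbf T_{xx}(x_0,y)\,dy\le k\sigma .
\end{equation}

By the first inequality, any limit of translates of our solutions satisfies $u_x=0$ and $P=0$. So
it is $\pm1$ or $\pm u_1(y-y_0)$. Consequently, $\eta:=\sup|u_x|$ tends to $0$, and the zero set
consists of entire graphs whose slopes tend to $0$ and whose mutual distances tend to infinity.
Each graph contributes $\sigma-o(1)$ to the second integral in \eqref{ham}, so there are at most
$k$ of them. Since the zero set is asymptotic to the rays, there are exactly $k$, which we denote
by $h_1<\dots<h_k$. The limits of $h_j(x)/x$ are the $a_j$ at $+\infty$, and the $b_j$, in reverse
order, at $-\infty$. We set $d_j:=h_{j+1}-h_j$.

Let $v:=1-|u|>0$. Off the zero set, $\Delta v=(2-3v+v^2)v$. For a small universal
$\epsilon_0>0$, the function $v-2v^2$ is a supersolution of $\Delta+1-3u^2$ in
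$\{v\le\epsilon_0\}$, where $3u^2-1\ge1$. The function $u_x$ is a bounded solution of this
operator. The maximum principle, the Harnack inequality for $v$ and interior estimates then give
\begin{equation}\label{tail}
|u_x|+|\nabla u_x|\le C\eta\,v,\qquad|\nabla u|\le Cv .
\end{equation}
In particular, on $\{v\le\epsilon_0\}$,
\begin{equation}\label{vyy}
v_{yy}=\big(2+O(v+\eta)\big)\,v\ge v .
\end{equation}
So $v$ decays exponentially with the vertical distance to the zero set. Moreover, $u_y$ vanishes
at exactly one point $m_j(x)$ between $h_j(x)$ and $h_{j+1}(x)$, and $m_j$ is smooth. We set
$m_0:=-\infty$ and $m_k:=+\infty$.

\subsection{An approximate Toda system}
We define
\[
p_j(x):=-\frac1\sigma\int_{m_{j-1}}^{m_j}u_xu_y\,dy,\qquad
f_j(x):=\frac1\sigma\,\mathbf T_{yy}(x,m_j(x))>0,
\]
with $f_0=f_k=0$. Since ${\rm div}\,\mathbf T=0$ and $u_y=0$ on the graph of $m_j$, we have the
exact identity
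\begin{equation}\label{mom}
p_j'=f_{j-1}-f_j .
\end{equation}

The bounded solutions of $(\Delta+1-3u_1^2(y))\,\psi=0$ in $\R^2$ are the multiples of $u_1'(y)$
\cite[section 8.1]{PW}. We apply this to the limits of translates of $u_x/\eta$. We find that
$u_x=-h_j'(x)\,u_y+o(\eta)$ within any fixed distance of the graph of $h_j$. Together with
\eqref{tail}, this yields
\begin{equation}\label{slope}
h_j'=p_j+o(\eta),\qquad\eta\le C\max_j\sup|h_j'| .
\end{equation}
By \eqref{mom}, the bounded functions $p_1+\dots+p_j$ are monotone. So $p_j$ has limits at
$\pm\infty$, and by \eqref{slope} these differ from the slopes of the corresponding rays by
$o(\eta)$. Hence $\int f_j$ and $\sup|p_j|$ are at most $C\delta+o(\eta)$. Using \eqref{slope}
again, we conclude that
\begin{equation}\label{size}
\eta+\sup|p_j|+\int_\R f_j\,dx\le C\delta,\qquad d_j'=q_j+o(\delta),\quad
\text{where }q_j:=p_{j+1}-p_j .
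\end{equation}

\begin{lemma}\label{le:force}
Let $e_j:=16\,\sigma^{-1}e^{-\sqrt2\,d_j}$. Then $f_j=e_j\exp\big(O(\delta d_j)+o(1)\big)$.
\end{lemma}

\begin{proof}
Fix $x$ and $\epsilon\le\epsilon_0$. Let $Y(t):=v(x,m_j-t)$ for $0\le t\le t_\epsilon$, where
$Y(t_\epsilon)=\epsilon$. We have $Y'(0)=0$ and $Y'\ge0$. By \eqref{vyy},
$\Theta:=Y''/Y-2=O(Y+\delta)$. The function $\omega:=Y'/Y-\sqrt2\tanh(\sqrt2t)$ satisfies
\[
\omega'=\Theta-\omega\,\big(Y'/Y+\sqrt2\tanh(\sqrt2t)\big),\qquad\omega(0)=0 .
\]
Hence $\int_0^{t_\epsilon}|\omega|\le C\int_0^{t_\epsilon}|\Theta|\le C(\delta d_j+\epsilon)$, and
\[
\epsilon=Y(0)\cosh(\sqrt2\,t_\epsilon)\exp\big(O(\delta d_j+\epsilon)\big).
\]
Near the graph of $h_j$, the solution is close to $\pm u_1(y-h_j)$. So we also have
\[
\epsilon=\big(2+O(\epsilon)+o(1)\big)\,e^{-\sqrt2\,(m_j-t_\epsilon-h_j)} .
\]
Since $t_\epsilon\to\infty$, we obtain
$Y(0)=4\exp\big(-\sqrt2\,(m_j-h_j)+O(\delta d_j+\epsilon)+o(1)\big)$. The same formula holds with
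$h_{j+1}-m_j$ in place of $m_j-h_j$. We multiply the two formulas and recall that $\epsilon$ is
arbitrary. The lemma follows, since $\sigma f_j=W(u)+\frac12u_x^2=(1+o(1))\,Y(0)^2$ at $(x,m_j)$.
\end{proof}

In particular, $f_j\le Ce_j^{9/10}$ everywhere, and $f_j=(1+o(1))\,e_j$ where
$e_j\ge\delta^{11}$. Since $|d_j'|\le C\delta$, the values of $e_j$ are comparable on intervals of
length $1/\delta$. So \eqref{size} gives $e_j\le C\delta^2$.

We also need to know that wide gaps contribute little. Let $N_j:=\{x:e_j(x)<\delta^9\}$. We claim
that
\begin{equation}\label{wide}
\int_{N_j}f_j\,|q_j|\,dx=o(\delta^2).
\end{equation}
Fix $\theta>0$. By \eqref{size}, the set $\{|q_j|\le\theta\delta\}$ contributes at most
$C\theta\delta^2$. The total variation of $q_j$ is at most $C\delta$. So the rest of $\R$ is covered
by at most $C/\theta$ intervals on which $|q_j|>\theta\delta/2$. On each of them, $d_j'$ has a sign
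and $|d_j'|\ge\theta\delta/4$. Changing variables from $x$ to $d_j$, we see that the integral of
$e_j^{9/10}$ over the part of such an interval in $N_j$ is at most $C\delta^7/\theta$. Since
$\theta$ is arbitrary, \eqref{wide} follows.

\subsection{The conserved quantities}
Let $L(p,e)$ be the symmetric tridiagonal $k\times k$ matrix with diagonal entries $p_j$ and off
diagonal entries $(e_j/\sqrt2)^{1/2}$, and let $I(p,e):={\rm Tr}\,L^m$. This is a polynomial in
$(p,e)$, homogeneous of degree $m$ when $p$ has weight $1$ and $e$ has weight $2$, and
$I(p,0)=\sum_jp_j^m$. By \cite{Fla}, it is a first integral of the Toda system
\[
p_j'=e_{j-1}-e_j,\qquad e_j'=-\sqrt2\,(p_{j+1}-p_j)\,e_j .
\]

Let $\hat e_j:=(e_j-\delta^{10})_+$. We differentiate $I(p,\hat e)$, use \eqref{mom}, and subtract
the identity which expresses that $I$ is a first integral. We obtain
\begin{equation}\label{dI}
\frac d{dx}I(p,\hat e)=\sum_j(f_j-\hat e_j)\,(\partial_{p_{j+1}}-\partial_{p_j})I
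+\sum_j\big(\hat e_j'+\sqrt2\,q_j\hat e_j\big)\,\partial_{e_j}I .
\end{equation}
Since $|p|\le C\delta$ and $\hat e\le C\delta^2$,
\[
|\partial_{e_j}I|\le C\delta^{m-2},\qquad
|(\partial_{p_{j+1}}-\partial_{p_j})I|\le C\delta^{m-2}|q_j|+C\delta^{m-3}\sum_i\hat e_i
\le C\delta^{m-1}.
\]

Outside $N_j$, Lemma~\ref{le:force} and \eqref{size} give
\[
f_j-\hat e_j=o(1)\,f_j\qquad\text{and}\qquad\hat e_j'+\sqrt2\,q_j\hat e_j=o(\delta)\,f_j .
\]
So the terms of index $j$ in \eqref{dI} contribute $o(\delta^m)$ to the integral over
$\R\setminus N_j$.

On $N_j$, we have $f_j\le C\delta^8$. Moreover, $e_i\le Cf_i$ wherever $\hat e_i>0$. The terms of
index $j$ are therefore bounded there by
\[
C\delta^{m-2}f_j\,\big(|q_j|+o(\delta)\big)+C\delta^{m+5}\sum_if_i .
\]
By \eqref{size} and \eqref{wide}, their integral over $N_j$ is $o(\delta^m)$ as well.

Finally, the rays are distinct, so $\hat e=0$ for $|x|$ large. Integrating \eqref{dI} over $\R$, we
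get
\[
\sum_jp_j(+\infty)^m-\sum_jp_j(-\infty)^m=o(\delta^m),
\]
which gives \eqref{goal}.

For the six rays of the statement, the unit directions add up to zero because $-3+1+2=0$. We have
$a=\epsilon\,(-3,1,2)+O(\epsilon^3)$ and $b=\epsilon\,(-2,-1,3)+O(\epsilon^3)$. Hence
$|a_2-b_2|>\delta/2$ for small $\epsilon$, and the first part of the theorem excludes this cone.
\qed

\begin{thebibliography}{99}

\bibitem{AKR} O. Agudelo, M. Kowalczyk and M. Rizzi, {\em Doubling construction for
$O(m)\times O(n)$-invariant solutions to the Allen-Cahn equation}, arXiv:1911.10881.

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, {\em Functions of bounded variation and free
discontinuity problems}, Oxford University Press, 2000.

\bibitem{CT} X. Cabr\'e and J. Terra, {\em Saddle-shaped solutions of bistable diffusion equations
in all of $\R^{2m}$}, J. Eur. Math. Soc. 11 (2009), 819-843.

\bibitem{DKPW} M. del Pino, M. Kowalczyk, F. Pacard and J. Wei, {\em Multiple-end solutions to the
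Allen-Cahn equation in $\R^2$}, J. Funct. Anal. 258 (2010), 458-503.

\bibitem{FK} D. Ferus and H. Karcher, {\em Non-rotational minimal spheres and minimizing cones},
Comment. Math. Helv. 60 (1985), 247-269.

\bibitem{Fla} H. Flaschka, {\em The Toda lattice. II. Existence of integrals}, Phys. Rev. B 9
(1974), 1924-1925.

\bibitem{Gua} M. Guaraco, {\em Min-max for phase transitions and the existence of embedded minimal
hypersurfaces}, J. Differential Geom. 108 (2018), 91-133.

\bibitem{Gui} C. Gui, {\em Hamiltonian identities for elliptic partial differential equations},
J. Funct. Anal. 254 (2008), 904-933.

\bibitem{HLW} H. Hong, H. Li and G. Wang, {\em The stable Bernstein theorem in $\R^7$},
arXiv:2609.15720.

\bibitem{HT} J. Hutchinson and Y. Tonegawa, {\em Convergence of phase interfaces in the van der
Waals-Cahn-Hilliard theory}, Calc. Var. 10 (2000), 49-84.

\bibitem{KW} N. Kapouleas and D. Wiygul, {\em The Lawson surfaces are determined by their
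symmetries and topology}, J. Reine Angew. Math. 786 (2022).

\bibitem{KS} R. Knops and C. Stuart, {\em Quasiconvexity and uniqueness of equilibrium solutions
in nonlinear elasticity}, Arch. Rational Mech. Anal. 86 (1984), 233-249.

\bibitem{KLPW} M. Kowalczyk, Y. Liu, F. Pacard and J. Wei, {\em End-to-end construction for the
Allen-Cahn equation in the plane}, Calc. Var. 52 (2015), 281-302.

\bibitem{Law} H. B. Lawson, {\em Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970),
335-374.

\bibitem{LS} S. Lee and L. Sarnataro, {\em A uniqueness theorem for Allen-Cahn global minimizers
asymptotic to the Simons cone}, arXiv:2611.13435.

\bibitem{LLW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei and K. Wu, {\em Sheeting property and
rigidity for stable solutions to the Allen-Cahn equation}, arXiv:2610.08499.

\bibitem{LWW} Y. Liu, K. Wang and J. Wei, {\em Global minimizers of the Allen-Cahn equation in
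dimension $n\ge8$}, J. Math. Pures Appl. 108 (2017), 818-840.

\bibitem{LW} Y. Liu and J. Wei, {\em Classification of finite Morse index solutions to the
elliptic sine-Gordon equation in the plane}, Rev. Mat. Iberoam. 38 (2022).

\bibitem{Mod0} L. Modica, {\em A gradient bound and a Liouville theorem for nonlinear Poisson
equations}, Comm. Pure Appl. Math. 38 (1985), 679-684.

\bibitem{Mod} L. Modica, {\em Monotonicity of the energy for entire solutions of semilinear
elliptic equations}, in Partial differential equations and the calculus of variations, Vol. II,
Birkh\"auser, 1989.

\bibitem{Mun} H. F. M\"unzner, {\em Isoparametrische Hyperfl\"achen in Sph\"aren}, Math. Ann. 251
(1980), 57-71.

\bibitem{OAI} OpenAI, {\em A positive resolution of De Giorgi's conjecture in dimension eight},
preprint (2026), github.com/openai/math.

\bibitem{PW} F. Pacard and J. Wei, {\em Stable solutions of the Allen-Cahn equation in dimension
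$8$ and minimal cones}, J. Funct. Anal. 264 (2013), 1131-1167; arXiv:1102.3446.

\bibitem{Sim} L. Simon, {\em Lectures on geometric measure theory}, Australian National
University, 1983.

\bibitem{WW} K. Wang and J. Wei, {\em Finite Morse index implies finite ends}, Comm. Pure Appl.
Math. 72 (2019), 1044-1119.

\bibitem{Whi} B. White, {\em The maximum principle for minimal varieties of arbitrary
codimension}, Comm. Anal. Geom. 18 (2010), 421-432.

\bibitem{Zhou} X. Zhou, {\em Min-max minimal hypersurface in $(M^{n+1},g)$ with $Ric>0$ and
$2\le n\le6$}, J. Differential Geom. 100 (2015), 129-160.

\end{thebibliography}
\end{document}
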